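# The Kodaira dimension and canonical volume of a projective threefold are symplectic invariants

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that symplectically deformation equivalent smooth projective threefolds have the same Kodaira dimension and the same canonical volume. The main step shows that genus-zero Gromov–Witten invariants detect the span of all divisors contracted by the minimal model program, including those contracted on singular models. It adapts Wilson's method of deforming a neighbourhood of an exceptional divisor and counting curves for a nearby almost complex structure.

## 1. Introduction

Two smooth complex projective varieties $X,X'$ are *symplectically deformation equivalent* if some diffeomorphism $X\to X'$ pulls a Kähler form back to a form that is joined to a Kähler form by a path of symplectic forms. Must they have the same Kodaira dimension? This is Question 1.1 of Wu [Wu].

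**Previous results.** For surfaces, $\kappa$ is even a diffeomorphism invariant (Friedman–Qin [FQ]). For threefolds it is not (Răsdeaconu [Ra]). Kollár [Ko] and Ruan [Ru2] proved that uniruledness is a symplectic deformation invariant, which settles the case $\kappa=-\infty$ in dimension three. Ruan [Ru1] used Gromov–Witten invariants to detect extremal rays of smooth threefolds.

For $\kappa\ge0$, the best result I know is [Wu, Theorem 1.2], from November 2026. It gives $\kappa(X)=\kappa(X')$ when both threefolds are iterated point blow-ups of smooth threefolds with nef canonical class. This includes non-uniruled threefolds with even canonical class. Blow-ups of curves, flips and singular minimal models are left open there.

We settle the question in dimension three, and obtain more.

**Theorem A.** *If $X$ and $X'$ are symplectically deformation equivalent smooth projective threefolds, then*
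$$\kappa(X)=\kappa(X')\qquad\text{and}\qquad \operatorname{vol}(K_X)=\operatorname{vol}(K_{X'}).$$

Here $\operatorname{vol}(K_X)=\limsup_m 6\,h^0(mK_X)/m^3$. We make no claim about higher dimensions or about individual plurigenera.

Cohomology has complex coefficients, and we identify $H^4(X)$ with $H_2(X)$. Define the space of *null classes*
$$N(X)=\{\gamma\in H^4(X):\ \langle\gamma,\alpha_1,\dots,\alpha_k\rangle_\beta=0\ \text{ for all }\beta\ne0,\ k\ge0,\ \alpha_i\in H^{\rm ev}(X)\},$$
where the brackets are genus-zero Gromov–Witten invariants.

**Theorem B.** *Let $X$ be a non-uniruled smooth projective threefold and $Y$ a minimal model of $X$.*

1. *The annihilator of $N(X)$ in $H^2(X)$ is spanned by the prime divisors contracted by $X\dashrightarrow Y$.*
2. *The quantum cohomology of $X$ determines a symmetric bilinear form $b_X$ on $N(X)^*$. There is an isomorphism $N(X)^*\cong H^2(Y)$ that takes the functional $K_X$ to $K_Y$, and takes $b_X$ to the form $(a,a')\mapsto K_Y\cdot a\cdot a'$.*

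**Method.** Wilson [Wi] shows that faces of the Kähler cone of a Calabi–Yau threefold carry nonzero Gromov–Witten invariants. His key idea is that a deformation need only exist near the exceptional locus. He deforms the local equations there, and uses almost complex structures and Gromov compactness to transfer the curve count to the original manifold. In §4 we apply this idea to contractions between terminal threefolds.

Singularities do no harm, because positive discrepancies keep the relevant curves away from them (§3). An algebraic estimate of the same kind is used for quantum periods in [HSY]. In §5 we prove Theorem B for one resolution of $Y$. In §6 we pass to all smooth models using Iritani's blow-up theorem. The idea of combining that theorem with weak factorization is due to Katzarkov–Kontsevich–Pantev–Yu [KKPY].

## 2. Results used

### 2.1. Gromov–Witten invariants

Curve classes are taken modulo torsion. The algebraic invariants agree with the symplectic ones [Si], so they are symplectic deformation invariants. We use two standard properties. Let $J$ be tamed by a Kähler form and let $\gamma$ be a smooth 2-cycle.

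* If no $J$-holomorphic genus-zero stable map of class $\beta$ meets $\gamma$, then all invariants of class $\beta$ with an insertion $\gamma$ vanish, including descendants.
* If $c_1\cdot\beta=1$, and all one-pointed stable maps of class $\beta$ through $\gamma$ are simple regular spheres with evaluation transverse to $\gamma$, then $\langle\gamma\rangle_\beta$ is their signed number.

### 2.2. Threefolds

A smooth projective threefold has $\kappa=-\infty$ if and only if it is uniruled. Otherwise it has a *minimal model* $Y$, which is projective, $\mathbb Q$-factorial and terminal, with $K_Y$ semiample (Mori, Miyaoka, Kawamata; see [Mo, Ka]). Then $\operatorname{vol}(K_X)=K_Y^3$.

The next statement is the main theorem of J. A. Chen [Ch], which builds on Hayakawa [Ha]. Conditions (W1)–(W3) describe the weighted blow-ups used in its proof.

**Theorem 2.1.** *A projective terminal threefold $Y$ has a resolution $Y_k\to\dots\to Y_0=Y$ in which every $Y_j$ is projective and terminal. Each map contracts one prime divisor to a singular point and is an isomorphism elsewhere. Analytically near that point it is a map $Z'\to Z$ of the following form.*

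* **(W1)** *$Z=\hat Z/\mu_r\subset A=\mathbb C^m/\mu_r$, for a diagonal action. Here $\hat Z=\{f_1=\dots=f_c=0\}$, $m=c+3$, and the $f_j$ are semi-invariant. Away from $0$, $\hat Z$ is smooth and the action on it is free.*
* **(W2)** *$Z'$ is the strict transform of $Z$ in the weighted blow-up $A'\to A$ defined by a primitive lattice vector $v=\frac1r(w_1,\dots,w_m)$, with $w_i\in\mathbb Z_{>0}$.*
* **(W3)** *The $w$-initial forms of the $f_j$, of weights $d_j$, define a reduced irreducible three-dimensional cone. They cut out the exceptional divisor $E\subset Z'$ inside the exceptional divisor $\mathcal E\subset A'$. The discrepancy of $E$ is $1/r$, that is,*
$$\textstyle\sum w_i-\sum d_j=r+1.\tag{2.1}$$

We make two harmless normalizations. If the cone lies in $\{x_i=0\}$, then $x_i$ belongs to the ideal of the initial forms, and we can eliminate $x_i$ together with one equation. So we assume that *$E$ lies in no coordinate hyperplane*. We also assume that *the $f_j$ are polynomials*. This follows from finite determinacy of isolated complete intersection singularities, using an equivariant coordinate change tangent to the identity to high order.

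### 2.3. The mirror theorem

Let $P$ be a smooth projective toric variety with toric divisors $D_\rho$. Let $\iota:V\hookrightarrow P$ be a transverse intersection of sections of nef line bundles $L_j$. For a nonzero integral class $\beta$ in the Mori cone of $P$, put
$$I_\beta=\prod_\rho\frac{\prod_{k\le0}(D_\rho+kz)}{\prod_{k\le D_\rho\cdot\beta}(D_\rho+kz)}\ \prod_j\prod_{k=1}^{L_j\cdot\beta}(L_j+kz)\ \in H^*(V)[z^{\pm1}].$$
Let $\mu_\beta(z)$ be the part of $zI_\beta$ with nonnegative powers of $z$.

**Theorem 2.2** (Givental's mirror theorem, in the generality of [CCIT, §5]; see [Wa, §1] for this form). *For $\gamma\in H^*(V)$,*
$$\int_V(zI_\beta-\mu_\beta)\,\gamma=\sum\frac1{k!}\Big\langle\mu_{\beta_1}(-\psi),\dots,\mu_{\beta_k}(-\psi),\frac{\gamma}{z-\psi}\Big\rangle^V_{b}.\tag{2.2}$$
*The sum is over decompositions $\beta=\iota_*b+\beta_1+\dots+\beta_k$ with $b$ effective or zero and the $\beta_i$ nonzero in the Mori cone. If $b=0$, we require $k\ge2$.*

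Iritani's theorem is stated in §6.

## 3. Spheres in terminal threefolds

Let $Z$ be an open subset of a projective threefold, and suppose $Z$ has terminal singularities. Let $B\supset\operatorname{Sing}Z$ be a closed subvariety of dimension at most one. Let $U$ be an open set with compact closure in $Z\setminus B$, and let $\delta$ be a smooth map from a real surface to $U$.

We consider almost complex structures $J$ on $Z_{\rm reg}$ that equal the given structure $J_0$ outside $U$. A *$J$-sphere* is a nonconstant map $u:\mathbb P^1\to Z$ that is $J$-holomorphic over $Z_{\rm reg}$ and holomorphic over $Z\setminus\overline U$. Put $\deg u=-K_Z\cdot u$.

**Lemma 3.1.** *For generic $J$ the following hold.*

1. *A $J$-sphere meeting $U$ has degree at least $0$. If its degree is $0$, it misses $B$.*
2. *A $J$-sphere meeting $\delta$ has degree at least $1$. If its degree is $1$, it misses $B$, it is simple and regular, and evaluation is transverse to $\delta$.*

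*Proof.* Choose a resolution $\pi:\tilde Z\to Z$ that is an isomorphism outside $B$ and for which $\pi^{-1}(B)=\bigcup F_i$ is a divisor. Then $K_{\tilde Z}=\pi^*K_Z+\sum a_iF_i$ with all $a_i>0$. The structure $J$ lifts to $\tilde Z$. A sphere $u$ meeting $U$ has a lift $\tilde u$, and
$$\deg u=c_1(\tilde Z)\cdot\tilde u+\sum a_i\,F_i\cdot\tilde u.$$
Since $J$ is integrable near $F_i$, we have $F_i\cdot\tilde u\ge0$, with equality only if $\tilde u$ misses $F_i$.

Perturbing $J$ in $U$ makes all simple spheres meeting $U$ regular, with evaluation transverse to $\delta$ [MS, §§3.2, 3.4]. Such spheres form moduli spaces of real dimension $2c_1\cdot\tilde u$. With a marked point on $\delta$, the dimension is $2c_1\cdot\tilde u-2$. Hence $c_1\cdot\tilde u\ge0$ in case 1 and $c_1\cdot\tilde u\ge1$ in case 2. This proves the lemma for simple spheres, and every sphere covers a simple one. ∎

## 4. The nonvanishing theorem

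Fix a step $Y_j\to Y_{j-1}$ in Theorem 2.1, with local form $Z'\to Z$ and exceptional divisor $E$, and put $X=Y_k$. The map $X\to Y_j$ is an isomorphism over the smooth locus of $Y_j$. Let $H$ be the pullback to $X$ of an ample divisor on $Y_{j-1}$. For $\beta\in H_2(X)$, let $\deg\beta$ be its intersection with the pullback of the $\mathbb Q$-Cartier divisor $-\frac1rE$.

**Theorem 4.1.** *Let $\gamma$ be a 2-cycle in $Z'_{\rm reg}$ lying over a sufficiently small neighbourhood of $0\in Z$. Then*
$$\sum_{H\cdot\beta=0,\ \deg\beta=1}\langle\gamma\rangle^X_\beta=\lambda\,(E\cdot\gamma),\qquad \lambda=(-1)^{r-1}\frac{(r-1)!\,\prod d_j!}{\prod w_i!}\ne0.$$

For example, $\lambda=2$ for the blow-up of a double point whose exceptional divisor is an irreducible quadric, and $\lambda=-1$ for $\frac12(1,1,1)$. These agree with the table in [Wu, §3].

We deform $Z'$ until it has a resolution inside a toric complete intersection. The deformation need not extend to $Y_j$ or lift to $X$.

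### Step 1. The local deformation

Fix a large integer $D$. Let $\Delta_j$ be the set of monomials of total degree at most $D$ and weight at least $d_j$ that have the same character as $f_j$. Put
$$f_{j,t}=f_j+\sum_{s\in\Delta_j}t_{j,s}\,s.$$
Let $O\subset A'$ be the preimage of $\{|x|<\varepsilon\}$. Let $Z'_t\subset O$ be cut out by the strict transforms of the $f_{j,t}$, with $t$ small.

By (W3), in each orbifold chart this is a complete intersection meeting $\mathcal E$ properly. So the $Z'_t$ form a flat family with $Z'_0=Z'$. Terminal singularities are stable under small deformation [Na, Ch. VI, §5]. After shrinking $\varepsilon$, we may therefore assume that $Z'_t$ is terminal for all small $t$.

Let $B_t$ be the intersection of $Z'_t$ with the torus orbits of $A'$ of codimension at least two. We claim that $\dim B_t\le1$ for small general $t$.

For orbits in $\mathcal E$, this follows by semicontinuity, because $E$ lies in no coordinate hyperplane. The other orbits are images of coordinate tori $(\mathbb C^*)^I$ with $|I|\le m-2$. There are two cases.

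* If $\mu_r$ acts freely on $(\mathbb C^*)^I$, then every $\Delta_j$ contains a monomial in the variables indexed by $I$. By Bertini's theorem the intersection has dimension at most $|I|-c\le1$.
* Otherwise $\hat Z\cap\mathbb C^I=\{0\}$ by (W1). The intersection then stays finite near $0$ for small $t$.

This proves the claim. The second case cannot occur for $|I|=m-1$, for dimension reasons. Thus the coordinate vectors $e_i$ are primitive in the lattice, and
$$\text{for all } i,j,\text{ some monomial of }\Delta_j\text{ does not involve }x_i.\tag{4.1}$$
Adjunction and (2.1) give $K_{Z'_t}\sim_{\mathbb Q}\frac1r\mathcal E|_{Z'_t}$.

Compactify $A$ to $\bar A=\mathbb P^m/\mu_r$, and let $\bar A'$ be its weighted blow-up. Choose a smooth projective toric resolution $P\to\bar A'$ whose fan refines the normal fans of the polytopes $\operatorname{conv}\Delta_j$. Then $\Delta_j$ spans a base-point-free linear system in a big line bundle $L_j$ on $P$.

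For general $t$, the $f_{j,t}$ define a smooth connected threefold $X_t\subset P$, transverse to all orbits. Over $O$ it is a resolution of $Z'_t$ and an isomorphism outside $B_t$. On $P$ and $X_t$, let $H$ be the pullback of the divisor at infinity of $\bar A$. Let $\deg$ be intersection with the pullback of $-\frac1r\mathcal E$.

### Step 2. A local count

Represent $\gamma$ by a smooth map from a closed oriented surface. By general position, it meets $E$ transversally at finitely many smooth points of $E$, all in the open orbit of $\mathcal E$. Let $U\subset Z'$ be a union of small coordinate balls around these points.

Embed $\bar A'$ in a projective space $\mathbb P$. Near each of these points choose holomorphic coordinates on $\mathbb P$, depending on $t$, in which $Z'_t$ is a fixed linear subspace. This transports $U$ to $Z'_t$, together with any structure $J$ equal to $J_0$ outside $U$. The cycle $\gamma$ also moves to $Z'_t$, since the family is differentiably trivial near it.

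If $J$ is close to $J_0$, a cut-off in the normal directions extends it to an almost complex structure on $\mathbb P$ tamed by the Fubini–Study form. Since $O$ retracts onto $\mathcal E$, we have $b_2(O)=1$. So the area of a $J$-sphere in $Z'_t$ is a fixed positive multiple of its degree. In particular, every $J$-sphere has positive degree.

The function $|x|^2$ is plurisubharmonic outside $U$. By the maximum principle, all $J$-spheres in $Z'_t$ lie in a fixed compact subset of $O$. Hence Gromov compactness in $\mathbb P$ applies to spheres of degree at most one, also when $t$ and $J$ vary.

Holomorphic spheres in $O$ lie in $\mathcal E$. So, for $t$ small and $J$ close to $J_0$, spheres of degree at most one miss a fixed neighbourhood of $\gamma\setminus U$. Fix such a $J$ that is generic for Lemma 3.1 on $Z'$, with $B=\operatorname{Sing}Z'$ and $\delta=\gamma\cap U$.

Consider degree-one spheres in $Z'_t$ with a marked point on $\gamma$, for structures $J'$, and let $(t,J')\to(0,J)$. Any limit is a stable map to $Z'$ of degree one that meets $\gamma$. Its nonconstant components all have positive degree. One of them meets $\gamma$, and so has degree at least one. Therefore the limit is a single sphere. By Lemma 3.1 it is simple, regular, transverse to $\gamma$ and contained in $Z'_{\rm reg}$.

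It follows that there are finitely many such marked spheres for $(0,J)$. Let $n$ be their signed number. By the implicit function theorem, the signed number is still $n$ for all $(t,J')$ near $(0,J)$.

Now fix a small general $t$. Move $\gamma$ slightly outside $U$ so that it misses $B_t$. Fix $J'$ near $J$ and generic for Lemma 3.1 on $(Z'_t,B_t)$.

### Step 3. The local count is a Gromov–Witten invariant

Let $V$ be either $X$ with the structure $J$, or $X_t$ with the structure $J'$. In both cases the structure is extended by the integrable one outside $U$. It is tamed by a Kähler form. On $X$ this holds because $J$ is close to $J_0$. On $X_t$, use the pullback of the Fubini–Study form plus a small Kähler form.

**Claim.** *Let $u$ be a genus-zero stable map to $V$ of class $\beta\ne0$, with $H\cdot\beta=0$ and $\deg\beta\le1$, that meets $\gamma$. Then $u$ has exactly one nonconstant component, and it is one of the spheres counted in Step 2.*

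Represent $H$ by the pullback of an ample divisor whose complement is an affine neighbourhood of the origin containing the images of $U$ and $\gamma$. The almost complex structure is integrable near this divisor. As $u$ is connected and $H\cdot\beta=0$, positivity of intersections shows that $u$ misses it. The maximum principle, applied to the squared norm on the affine complement, now confines $u$ to the part of $V$ over $O$. For $V=X$, this is where we use that $\gamma$ and $U$ lie close to $E$.

All components of $u$ therefore have nonnegative degree. The nonconstant ones of degree zero are contracted in $Z'$ or $Z'_t$, so they lie over $B$ or $B_t$. Some nonconstant component meets $\gamma$. By Lemma 3.1 it has degree exactly one and misses $B$ or $B_t$. Every other component has degree zero, and is constant by connectedness. This proves the claim.

By §2.1, we conclude that
$$\sum_{H\cdot\beta=0,\ \deg\beta=1}\langle\gamma\rangle_\beta^X\;=\;n\;=\sum_{H\cdot b=0,\ \deg b=1}\langle\gamma\rangle_b^{X_t}.\tag{4.2}$$

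### Step 4. Evaluation

The relation $rv=\sum w_ie_i$ defines a class $\beta_0\in H_2(P,\mathbb Z)$ with
$$D_{e_i}\cdot\beta_0=w_i,\qquad D_v\cdot\beta_0=-r,\qquad D_\rho\cdot\beta_0=0\ \text{ for all other }\rho.$$
It lies in the Mori cone, by convexity of the support functions of nef divisors. We have $H\cdot\beta_0=0$ and $\deg\beta_0=1$.

Write $\varphi_j(u)=\min_{s\in\Delta_j}\langle s,u\rangle$, so that $L_j\equiv-\sum_\rho\varphi_j(v_\rho)D_\rho$, where $v_\rho$ is the primitive generator of $\rho$. We have $\varphi_j(v)=d_j/r$, and $\varphi_j(e_i)=0$ by (4.1). Hence $L_j\cdot\beta_0=d_j$. By (2.1), the $H^2$-component of $zI_{\beta_0}$ is
$$\lambda\,z^{\,r+\sum d_j-\sum w_i}D_v=\lambda z^{-1}D_v.$$
So the left side of (2.2), for $V=X_t$ and $\beta=\beta_0$, is $\lambda(E\cdot\gamma)z^{-1}$.

Now consider the right side. The classes $H$ and $aH-\mathcal E$, for $a\gg0$, are nef on $P$. So in any decomposition of $\beta_0$, every summand has $H$-degree zero and $0\le\deg\le1$.

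*Terms with $b=0$.* Since $H$ is big, it is the sum of an ample class and an effective toric $\mathbb Q$-divisor. As $H\cdot\beta_i=0$, some $D_\rho$ has $D_\rho\cdot\beta_i<0$. This $D_\rho$ divides $\mu_{\beta_i}$. Since $k\ge2$ and $\gamma\in H^4$, the product of the insertions vanishes on the threefold $X_t$. These terms are zero.

*Terms with $b\ne0$.* By Step 3, such a term vanishes unless $b$ is the class of one of the counted spheres. These spheres miss all toric divisors exceptional over $\bar A'$. Those divisors, together with $H$ and $\mathcal E$, span $H^2(P)$. Hence $\iota_*b=\beta_0$ for every counted sphere, which forces $k=0$.

The coefficient of $z^{-1}$ on the right side of (2.2) is therefore $n$. So $n=\lambda(E\cdot\gamma)$, and (4.2) proves Theorem 4.1. ∎

## 5. Reading the minimal model from quantum cohomology

### 5.1. The form $b_X$

Let $X$ be any non-uniruled smooth projective threefold. Let $\star$ be the big quantum product on $H^{\rm ev}(X)$, with parameter $\tau=\tau_0+\tau_2+\tau_4+\tau_6$. Its structure constants are series $\sum Q^\beta F_\beta(\tau)$, where $F_\beta$ is a power series in $\tau_2$ and a polynomial in $\tau_4$. Let $\mathbb K$ be a field containing the integral domain they generate. Write $(\ ,\ )$ for the Poincaré pairing.

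Invariants with $\beta\ne0$ and a point insertion vanish. Hence $\mathbb K\,\mathrm{pt}$ is an ideal. So are
$$\mathfrak m=\mathrm{pt}^\perp=(H^2\oplus H^4\oplus H^6)\otimes\mathbb K,\qquad \mathfrak n=(N(X)\oplus\mathbb C\,\mathrm{pt})\otimes\mathbb K,$$
$$\mathcal M=\{x\in\mathfrak m:\ x\star\mathfrak m\subset\mathfrak n\}.$$
By the divisor equation, a class $\gamma\in H^4(X)$ is null if and only if $\mathfrak m\star\gamma\subset\mathbb K\,\mathrm{pt}$.

For $x\in\mathfrak m$, let $\bar x\in N(X)^*\otimes\mathbb K$ be the functional $\gamma\mapsto(x,\gamma)$. Call $X$ *split* if $x\mapsto\bar x$ maps $\mathcal M$ onto $N(X)^*\otimes\mathbb K$.

For $x,y,w\in\mathcal M$ we have $x\star y\in\mathfrak n$. So $(x\star y,w)$ depends on $w$ only through $\bar w$. By symmetry the same holds for $x$ and $y$. If $X$ is split, we obtain a symmetric trilinear form on $N(X)^*\otimes\mathbb K$, and from it a bilinear form:
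$$C_X(\bar x,\bar y,\bar w)=(x\star y,w),\qquad b_X=C_X(\overline{K_X},\cdot,\cdot).$$
We call $b_X$ *constant* if it takes values in $\mathbb C$ on $N(X)^*$. These notions are unaffected by enlarging $\mathbb K$. They depend only on the cohomology ring, $c_1$ and the genus-zero invariants.

### 5.2. A resolution of a minimal model

Let $Y$ be a minimal model, and let $\pi:X=Y_k\to Y$ be as in Theorem 2.1. Let $E_1,\dots,E_k\subset X$ be the strict transforms of the successive exceptional divisors. Their union is the exceptional locus of $\pi$. Since $Y$ is $\mathbb Q$-factorial with rational singularities, [KM, 12.1.6] gives
$$H^2(X)=\pi^*H^2(Y)\oplus\bigoplus\mathbb CE_i,\tag{5.1}$$
with $\pi^*$ injective.

**Lemma 5.1.** *Suppose some genus-zero invariant of class $\beta\ne0$ is nonzero. Then one of the following holds.*

* **(i)** *All holomorphic stable maps of class $\beta$ lie in $\bigcup E_i$.*
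* **(ii)** *$\pi^*K_Y\cdot\beta=0$, and $E_i\cdot\beta=0$ for all $i$.*

*Proof.* If the pullback of an ample class on $Y$ vanishes on $\beta$, we are in case (i). Assume it does not.

Let $U\subset Y$ be the complement of small closed balls around the singular points. Take $J$ generic for Lemma 3.1 and close to $J_0$, and lift it to $X$. There is a $J$-holomorphic stable map of class $\beta$. By Gromov compactness, each of its components is homologous to a holomorphic curve. So the nef class $\pi^*K_Y$ is nonnegative on each component.

A component not contracted by $\pi$ meets $U$, since the balls contain no compact holomorphic curves. By Lemma 3.1(1), it has $K_Y$-degree zero and misses $\bigcup E_i$. There is at least one such component. By connectedness, all nonconstant components are of this kind. This gives (ii). ∎

**Proposition 5.2.** *We have $N(X)=\{\gamma:\ E_i\cdot\gamma=0\text{ for all }i\}$. Hence $N(X)^*=H^2(Y)$ by (5.1), and $\overline{K_X}=K_Y$. Moreover $X$ is split, and $b_X(a,a')=K_Y\cdot a\cdot a'$.*

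*Proof.* Suppose $E_i\cdot\gamma=0$ for all $i$. Then $\gamma$ restricts to zero in $H^4(\bigcup E_i)=\bigoplus H^4(E_i)$. So invariants of type (i) with an insertion $\gamma$ vanish. In case (ii) we have $c_1\cdot\beta=0$. By dimension, an invariant with an $H^4$ insertion and only even insertions must then contain the unit, so it vanishes too. Thus $\gamma$ is null.

Conversely, let $\gamma$ be null. Suppose that $E_j\cdot\gamma\ne0$, with $j$ maximal. Let $X^\circ\subset X$ be the preimage of a small neighbourhood of the centre of $Y_j\to Y_{j-1}$. Let $F\subset X^\circ$ be the union of those $E_i$ with $i>j$ that lie in $X^\circ$.

By the negativity lemma, $E_j$ and the components of $F$ are linearly independent in $H^2(X^\circ)$. So there is an integral class $\gamma_0\in H_2(X^\circ)$ with $E_j\cdot\gamma_0\ne0$ that is orthogonal to the components of $F$. The exact sequence
$$H_2(X^\circ\setminus F)\to H_2(X^\circ)\to H^4(F)$$
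lets us represent a multiple of $\gamma_0$ by a cycle in $X^\circ\setminus F=Z'_{\rm reg}$. By Theorem 4.1, $\langle\gamma_0\rangle_\beta\ne0$ for some class $\beta$ contracted by $X\to Y_{j-1}$.

Holomorphic curves of class $\beta$ lie in $\bigcup_{i\ge j}E_i$. On this set, $\gamma$ restricts to a nonzero multiple of $\gamma_0$. Hence $\langle\gamma\rangle_\beta\ne0$, a contradiction. This determines $N(X)$.

Now let $L\in\pi^*H^2(Y)$. It restricts to zero on each $E_i$, so $L\cup\mathfrak m\subset\mathfrak n$. The quantum correction of class $\beta$ to $L\star a$ carries the factor $L\cdot\beta$, which vanishes in case (i). In case (ii), dimension and the divisor equation show that the correction is a multiple of $\beta$, and $\beta\in N(X)$. So $L\in\mathcal M$, and $X$ is split.

Finally, $\pi^*K_Y\cdot\beta=0$ in both cases. So $\pi^*K_Y\star a=\pi^*K_Y\cup a$ for all $a$, which gives the formula for $b_X$. ∎

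## 6. Blow-ups

**Proposition 6.1.** *Let $X$ be a non-uniruled smooth projective threefold. Let $\varphi:\tilde X\to X$ be the blow-up of a point or of a smooth connected curve. Then $N(\tilde X)=\varphi^*N(X)$. Moreover, $\tilde X$ is split with $b_{\tilde X}$ constant if and only if $X$ is split with $b_X$ constant, and in that case the two forms agree.*

### 6.1. Iritani's theorem

Let $W$ be the centre, $\ell$ its codimension and $D$ the exceptional divisor. We set all odd parameters to zero. We work over Iritani's graded ring
$$R=\mathbb C[z]((q^{-1/s}))[[Q,\tilde\tau]],$$
where $s$ is a suitable positive integer, $\deg z=2$ and $\deg q=2(\ell-1)$. A class $\tilde\beta$ on $\tilde X$ has Novikov monomial $Q^{\varphi_*\tilde\beta}q^{-D\cdot\tilde\beta}$.

**Theorem 6.2** ([Ir1, Theorems 1.1 and 5.18, Corollary 1.2]; see also [Ir2, §2]). *There are a formally invertible change of variables $\tilde\tau\mapsto(\tau,\varsigma_1,\dots,\varsigma_{\ell-1})$ and an $R$-linear isomorphism of quantum $D$-modules*
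$$\Psi=(\Psi_X,\Psi_W):\ \mathrm{QDM}(\tilde X)\to\tau^*\mathrm{QDM}(X)\oplus\bigoplus_j\varsigma_j^*\mathrm{QDM}(W)$$
*that preserves the connections and the pairings. The maps $\tau$ and $\Psi_X$ respect the gradings. The differential $\theta$ of the change of variables is an isomorphism of quantum cohomology rings. At $Q=\tilde\tau=0$,*
$$\tau=O(q^{-1}),\qquad\Psi_X=\varphi_*+O(q^{-1}),\tag{6.1}$$
*and the $H^0$-component of each $\varsigma_j$ is nonzero.*

By homogeneity, $\tau|_{Q=\tilde\tau=0}$ has components only in $H^{\ge4}(X)$. Each $F_\beta$ is polynomial in these components, and the change of variables is invertible. So the substitution $\tau=\tau(\tilde\tau)$ is injective on the ring of structure constants of $X$. We may therefore use the fraction field of $R|_{z=0}$ as $\mathbb K$ for both $X$ and $\tilde X$.

We recall the connections. Let $\partial$ be one of the derivations $\partial/\partial\tilde\tau^i$, $\xi Q\partial_Q$ with $\xi$ ample on $X$, or $q\partial_q$. On $X$,
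$$\nabla_\partial=\partial+z^{-1}(\partial\tau+\xi_\partial)\star,$$
where $\xi_\partial=0,\ \xi,\ 0$ in the three cases. On $\tilde X$ the same formula holds with $\tilde\tau$ in place of $\tau$, and with $\xi_\partial=0,\ \varphi^*\xi,\ -D$. There is also the operator $\nabla_{z\partial_z}=z\partial_z-z^{-1}\mathsf E\star+\mu$, where $\mathsf E$ is the Euler field and $\mu$ the grading operator.

The standard fundamental solution $S_X$ [Ir1, (2.5)] satisfies
$$S_X=\mathrm{id}+O(z^{-1}),\qquad S_X|_{Q=0}=e^{\tau/z},\qquad S_X\nabla_\partial=(\partial+z^{-1}\xi_\partial\cup)\,S_X.$$
Since $X$ is not uniruled, $S_X\mathrm{pt}=e^{\tau_0/z}\mathrm{pt}$. The same statements hold on $\tilde X$.

### 6.2. Proof of Proposition 6.1

Call a section $\sigma$ *horizontal* if $\nabla_\partial\sigma=z^{-1}(\partial\tilde\tau_0)\sigma$ for all the derivations $\partial$ above. We use the following observation, on $X$ or on $\tilde X$, either exactly or modulo the span of $\mathrm{pt}$.

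$(*)$ *If $\sigma$ is horizontal, then $y=e^{-\tilde\tau_0/z}S\sigma$ is independent of $\tilde\tau$, $Q$ and $q$, and $\xi_\partial\cup y=0$ for all $\partial$.*

Indeed, $(\partial+z^{-1}\xi_\partial)y=0$. This gives independence of $\tilde\tau$. Each monomial $Q^\beta q^a\ne1$ is an eigenvector of some $\partial$ with nonzero eigenvalue. Its coefficient in $y$ vanishes because $\xi_\partial$ is nilpotent.

**Step 1: $\Psi_W$ vanishes on $N(\tilde X)\oplus\mathbb C\,\mathrm{pt}$.** The operator $T=z\nabla_{z\partial_z}+\tilde\tau_0$ commutes with $\Psi$. Modulo $z$ it equals $\tilde\tau_0-\mathsf E\star$. It preserves the $R$-span of $N(\tilde X)\oplus\mathbb C\,\mathrm{pt}$, and is nilpotent there modulo $z$.

On each $W$-summand, $T$ modulo $z$ has nonzero determinant. To see this, set $Q=\tilde\tau=0$, where it becomes cup product with a class whose $H^0$-component is nonzero. If the restriction of $\Psi_W$ were nonzero, its lowest coefficient in $z$ would intertwine a nilpotent operator with an injective one. This is impossible.

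**Step 2: $\Psi_X\mathrm{pt}=\mathrm{pt}$ and $\tau_0=\tilde\tau_0$.** The section $\sigma=\Psi_X\mathrm{pt}$ is horizontal. By $(*)$, we can compute $y$ by setting $Q=\tilde\tau=0$ and taking the coefficient of $q^0$. Then (6.1) gives $y=\mathrm{pt}$. So $\sigma=e^{(\tilde\tau_0-\tau_0)/z}\mathrm{pt}$. As $\sigma$ has no negative powers of $z$, both assertions follow.

**Step 3: null classes.** Write $\equiv$ for equality modulo $\mathrm{pt}$. On either variety, a constant class in $H^4$ is horizontal modulo $\mathrm{pt}$ if and only if it is null. On $X$ this uses Step 2 and the fact that the vectors $\partial\tau/\partial\tilde\tau^i$ span $H^{\rm ev}(X)\otimes\mathbb K$.

Let $\gamma'\in N(\tilde X)$ and $\sigma=\Psi_X\gamma'$. As in Step 2, $y\equiv\varphi_*\gamma'$. Thus $\sigma\equiv\varphi_*\gamma'+O(z^{-1})$. Since $\sigma$ has no negative powers of $z$,
$$\Psi_X\gamma'\equiv\varphi_*\gamma'.\tag{6.2}$$
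In particular $\varphi_*\gamma'$ is null.

Conversely, let $\gamma\in N(X)$ and $\sigma=\Psi^{-1}(\gamma,0)$. This section is horizontal modulo $\mathrm{pt}$ and homogeneous of degree four. By $(*)$,
$$y\equiv\gamma'+z\alpha+z^2\alpha_0,$$
with constant classes $\gamma'\in H^4(\tilde X)$, $\alpha\in H^2(\tilde X)$ and $\alpha_0\in H^0(\tilde X)$. Also by $(*)$, an ample class $a\varphi^*\xi-D$ kills $y$ modulo $\mathrm{pt}$. Hard Lefschetz gives $\alpha=0$ and $\alpha_0=0$. As before, $\sigma\equiv\gamma'$. So $\gamma'$ is null, and $\varphi_*\gamma'=\gamma$ by (6.2).

It remains to see that $D\cdot\gamma'=0$ for every $\gamma'\in N(\tilde X)$. Write $\Psi_X\gamma'=\gamma+h\,\mathrm{pt}$ with $h\in R$. Apply $\nabla_{q\partial_q}$ and compare coefficients of $z^{-1}$. This gives
$$-D\cdot\gamma'=(q\partial_q\tau_2)\cdot\gamma.$$
The right side vanishes at $Q=\tilde\tau=0$. Hence $D\cdot\gamma'=0$ and $\gamma'=\varphi^*\gamma$.

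We have proved that $N(\tilde X)=\varphi^*N(X)$. Under this identification, $K_{\tilde X}$ and $K_X$ define the same functional.

**Step 4: the forms.** Put $\Psi_0=\Psi|_{z=0}$. It is an isometry. Compatibility with the connections gives $\Psi_0(a\star a')=\theta(a)\star\Psi_0(a')$. Thus $\Psi_0(a)=\theta(a)\star e$, where $e=\Psi_0(1)$ is a unit. In particular, $\Psi_0$ and $\theta$ have the same effect on ideals.

By Steps 1–3, $\Psi_0$ maps $\tilde{\mathfrak n}$ onto $\mathfrak n\oplus0$. It maps $\tilde{\mathfrak m}=\mathrm{pt}^\perp$ onto the sum of $\mathfrak m$ and the $W$-summands. Those summands are unital rings, so $\theta$ and $\Psi_0$ both map $\tilde{\mathcal M}$ onto $\mathcal M\oplus0$.

Let $x\in\tilde{\mathcal M}$ and $\gamma\in N(X)$. By (6.2),
$$(x,\varphi^*\gamma)=(\Psi_0x,\gamma).$$
Since $(e,\mathrm{pt})=(1,\mathrm{pt})=1$, the $X$-component of $e$ lies in $1+\mathfrak m$. Therefore $e\star\gamma\equiv\gamma$, and $(\Psi_0x,\gamma)=(\theta x,\gamma)$. So $x$, $\Psi_0x$ and $\theta x$ define the same functional on null classes.

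It follows that $\tilde X$ is split if and only if $X$ is. In that case the identity
$$(x\star y,w)=(\theta x\star\Psi_0y,\Psi_0w)$$
shows that $C_{\tilde X}=C_X$ over $\mathbb K$. Hence $b_{\tilde X}=b_X$ over $\mathbb K$, and one is constant exactly when the other is. ∎

## 7. Proofs of the theorems

*Proof of Theorem B.* Proposition 5.2 proves the theorem for the resolution $Y_k$ of $Y$. By weak factorization [AKMW], $X$ is connected to $Y_k$ by blow-ups and blow-downs of smooth projective threefolds along smooth centres. None of these threefolds is uniruled. Proposition 6.1 carries assertion 2 along this chain.

For assertion 1, Proposition 6.1 gives $N(\tilde X)^\perp=\varphi^*N(X)^\perp+\mathbb CD$. The span of the divisors contracted in $Y$ obeys the same rule, because a birational map from a smooth threefold to a minimal model extracts no divisor. ∎

*Proof of Theorem A.* If one of $X,X'$ is uniruled, so is the other [Ko, Ru2]. Then both have $\kappa=-\infty$ and volume zero.

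Otherwise, the diffeomorphism identifies the cohomology rings, the orientations, the canonical classes and the genus-zero invariants. It therefore identifies the triple $(N(X)^*,\overline{K_X},b_X)$ with the corresponding triple of $X'$.

Write $K=\overline{K_X}$ and $b=b_X$. By Theorem B,
$$\operatorname{vol}(K_X)=K_Y^3=b(K,K).$$
Since $K_Y$ is the pullback of an ample $\mathbb Q$-divisor from a variety of dimension $\kappa(X)$, we also have
$$\kappa(X)=\begin{cases}3&\text{if }b(K,K)\ne0,\\ 2&\text{if }b(K,K)=0\text{ and }b(K,\cdot)\ne0,\\ 1&\text{if }b(K,\cdot)=0\text{ and }b\ne0,\\ 0&\text{if }b=0.\end{cases}$$
Both the volume and the Kodaira dimension thus depend only on the triple, so they agree for $X$ and $X'$. ∎
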